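\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{claim}[1]{\par\smallskip\noindent\textsc{#1. }\itshape}{\par\smallskip}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\triangle$}}{\end{proof}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\NH}{\mathcal{N}}
\newcommand{\Cond}{\mathrm{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Density Points of Hyperbolic Exponential Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a parameter in the family $E_\kappa:z\mapsto\exp(z)+\kappa$ is a
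Lebesgue density point of hyperbolic parameters whenever the derivatives along
its singular orbit have summable reciprocals. This covers all escaping and all
Collet--Eckmann parameters, with no restriction on the recurrence of the
singular value. In particular, all these parameters form a set of zero area.
\end{abstract}

\maketitle

\section{Introduction}

Euler's infinite exponential is the sequence
\[ \lambda_0:=0,\qquad \lambda_{n+1}:=e^{\lambda\cdot\lambda_n}. \]
For complex $\lambda$, it may converge to a cycle, tend to infinity, or do
neither. The second possibility is well understood topologically. By the
classification of F\"orster, Rempe and Schleicher \cite{FRS}, the corresponding
parameters form uncountably many disjoint curves. Their union has Hausdorff
dimension two \cite{Qiu}.

What happens if $\lambda$ is chosen at random near one of these curves, or near
any other parameter for which the sequence is expanding? For real quadratic
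maps and for rational maps, chaotic behavior persists with positive probability
\cite{Jakobson,Rees}. For the infinite exponential, the opposite is true.

\begin{thm}\label{thm:main}
Let $\lambda\neq0$ satisfy
$\sum_{n\geq1}|\lambda^n\lambda_1\cdots\lambda_n|^{-1}<\infty$; this holds, for
example, if $\lambda_n\to\infty$. Then $\lambda$ is a Lebesgue density point of
the set of parameters for which the sequence converges to an attracting cycle.
\end{thm}

We shall work with the maps
\[ E_\kappa:\C\to\C;\quad z\mapsto\exp(z)+\kappa, \]
which are affinely conjugate to $w\mapsto\exp(\lambda w)$ for
$\lambda=e^\kappa$. Let $\Hyp$ be the set of \emph{hyperbolic} parameters, for
which $E_\kappa$ has an attracting cycle, and let $\NH:=\C\setminus\Hyp$. A
parameter is \emph{summable} if
\[ \sum_{n\geq0}\frac1{|(E_\kappa^n)'(\kappa)|}<\infty . \]
In these terms, Theorem~\ref{thm:main} says that \emph{every summable parameter
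is a density point of $\Hyp$}. Escaping parameters are summable. So are
Collet--Eckmann parameters, for which the derivatives grow exponentially; these
include all non-recurrent parameters whose singular value is in the Julia set
\cite{Benini}. A summable singular orbit may also be recurrent, or even dense in
the plane, and we make no assumption on how quickly it returns.

A first step in the proof is that \emph{summable parameters have zero area}
(Theorem~\ref{thm:area}). So there is no analog of the theorems of Jakobson and
Rees for exponential maps. Since the lower Lyapunov exponent of the singular
value is nonnegative on $\NH$ \cite{LPS}, it also follows that this exponent
equals zero for almost every non-hyperbolic parameter.

Density of hyperbolicity is a central conjecture for this family \cite{RS}, and
its natural strengthening is that $\Hyp$ has full measure. We do not prove
this: non-summable parameters remain untreated. Nor do we address the question
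from \cite{FRS} whether all parameter rays land.

\smallskip\noindent\textsc{Historical remarks. }
Devaney \cite{Devaney} showed that $\exp$ is not structurally stable, and Wang
and Zhang \cite{WZ} that it is a density point of hyperbolic maps. For
Misiurewicz parameters, whose singular orbit is bounded and lies in the Julia
set, Bade\'nska \cite{Badenska} proved that they have zero area and Dobbs
\cite{Dobbs} that they are density points of $\Hyp$. Aspenberg and Cui \cite{AC}
showed that non-recurrent parameters have zero area and can be approximated by
hyperbolic ones; see \cite{CHW} for recent work on escaping maps. The results on
area and density just listed all concern singular values that do not recur.
Under the summability condition, instability was studied by Makienko and Sienra
\cite{MS}, Urba\'nski and Zdunik \cite{UZ} and Astorg \cite{Astorg}.

For interval maps, Gao and Shen \cite{GS}, extending work of Tsujii
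\cite{Tsujii}, proved that summable maps are density points of
\emph{Collet--Eckmann} maps. Section~\ref{sec:expansion} is modeled on the
passage from large derivatives to backward contraction in \cite{BRSS} and on the
decomposition of orbits in \cite{LPS}. The transversality argument in
Section~\ref{sec:transfer} follows the method of Levin \cite{Levin}, which is
also used in \cite{MS,UZ}.

\section{Preliminaries}

We write $f:=E_\kappa$ when the parameter is understood, and $\D(x,r)$ for the
open disk of radius $r$ about $x$. The \emph{depth} of a point is
$\beta(x):=-\re x$, so that
\[ |f'(x)|=|f(x)-\kappa|=e^{-\beta(x)}. \]
Thus an orbit comes close to the singular value exactly when it has just been
deep. Along the singular orbit, we set
\[ z_j:=f^j(\kappa),\quad D_j:=(f^j)'(\kappa),\quad \beta_j:=\beta(z_j),\quad
   u_j:=\log|D_{j+1}|=\log|D_j|-\beta_j. \]
All these are functions of $\kappa$, and $\log D_j$ denotes the entire function
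$z_0+\dots+z_{j-1}$. A prime on them means differentiation by $\kappa$. By
induction,
\begin{equation}\label{eq:derivative}
 z_k'=D_k\cdot T_k,\qquad\text{where}\quad T_k:=\sum_{j=0}^k\frac1{D_j}.
\end{equation}
A time $k$ is a \emph{record} if $\beta_k>\beta_j$ for all $j<k$.

Let $x_0,\dots,x_m$ be an orbit of $f$; we call $m$ its \emph{length}. We denote
by $\rho(x_0,\dots,x_m)$ the radius of the largest disk about $x_m$ on which the
branch of $f^{-m}$ taking $x_m$ to $x_0$ is defined. Such branches are
univalent. We abbreviate $\rho_k:=\rho(z_0,\dots,z_k)$. As $\kappa$ is an
omitted value,
\begin{equation}\label{eq:rhobound}
 \rho_k\leq|z_k-\kappa|=|D_k|/|D_{k-1}|\qquad(k\geq1).
\end{equation}

We use Koebe's theorems, Vitali's covering lemma, and the following standard
facts.

\begin{prop}[Fatou and Julia sets \cite{BR,Bergweiler,EL}]\label{prop:classical}
Repelling periodic points are dense in the Julia set of $f$. If an open set $U$
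meets the Julia set and $K\subset\C\setminus\{\kappa\}$ is compact, then
$K\subset f^p(U)$ for all large $p$. If the Fatou set is nonempty, then either
$\kappa$ lies in an attracting or parabolic basin, or $f$ has a Siegel disk.
\qed
\end{prop}

\begin{lem}[Attracting cycles]\label{lem:attracting}
The parameter $\kappa$ is hyperbolic if, for some $k$,
\begin{enumerate}
\item[(a)] $\rho_k\geq1$ and $u_k<-3$, or
\item[(b)] $\beta_k\geq3+\log\Sigma_k$, where $\Sigma_k:=\sum_{j\leq k}|D_j|$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $s:=1/(4|D_k|)$ in case (a) and $s:=1/(4\Sigma_k)$ in case (b). Then $f^k$
maps $\D(\kappa,s)$ into $\D(z_k,1)$. In case (a), this is Koebe's theorem. In
case (b), it follows by induction that $|(f^j)'|\leq2|D_j|$ on this disk for
$j\leq k$. So $f^{k+1}$ maps $\D(\kappa,s)$ into $\D(\kappa,e^{1-\beta_k})$, and
$e^{1-\beta_k}<s$.
\end{proof}

\begin{lem}[Inverse branches]\label{lem:branches}
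Let $x_0,\dots,x_m$ be an orbit with $m\geq1$, and let $t>0$.
\begin{enumerate}
\item[(a)] Suppose that $|(f^{m-j})'(y_j)|\geq t/32$ for all $j<m$ and all orbits
$y_j,\dots,y_m$ with $|y_m-x_m|<t/2$ and $|y_i-x_i|\leq16$ for $j\leq i<m$. Then
$\rho(x_0,\dots,x_m)\geq t/2$.
\item[(b)] Suppose that $\rho(x_1,\dots,x_m)\geq t/2$. Then either
$|(f^m)'(x_0)|\geq t/16$, or
\[ |z_{m-1}-x_m|<t/4\quad\text{and}\quad|(f^{m-1})'(x_1)|\geq|D_{m-1}|/7. \]
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $s\leq t/2$ be maximal such that all branches along the orbit are defined
on $\D(x_m,s)$ and stay within distance $16$ of the respective points $x_j$.
Their derivatives there are at most $32/t$. If $s<t/2$, they extend continuously
to the closed disk and stay at distance less than $16$. Since $f$ has no critical
points, they then extend to a larger disk, a contradiction.

(b) Let $\psi$ be the branch taking $x_m$ to $x_1$, and note that
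$|(f^m)'(x_0)|=|x_1-\kappa|/|\psi'(x_m)|$. If $\kappa\notin\psi(\D(x_m,t/4))$,
the first alternative follows from the $1/4$-theorem. Otherwise
$\kappa=\psi(z_{m-1})$ with $z_{m-1}\in\D(x_m,t/4)$, and the second alternative
follows from the distortion theorem.
\end{proof}

\section{Expansion along Orbits}\label{sec:expansion}

Fix $\Lambda_0:=2000$. We say that $\kappa$ satisfies condition
$\Cond(n,b,\Lambda)$ if
\[ u_j\geq\Lambda\quad\text{for all $j<n$ with $\beta_j>b$}. \]
If $\kappa$ is summable, then $u_j\to\infty$. Hence for every $\Lambda$ there is
$b$ such that $\Cond(\infty,b,\Lambda)$ holds. We first show that this condition
forces expansion along \emph{every} orbit that ends near its deepest point.

\begin{prop}[Orbits ending deep]\label{prop:deep}
Suppose that $\Cond(n,b,\Lambda)$ holds with $\Lambda\geq\Lambda_0$. Let
$x_0,\dots,x_m$ be an orbit with $1\leq m\leq n$ and $\beta(x_m)>b$, and set
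\[ t:=\min\bigl(\beta(x_m)-b,\ \Lambda/10\bigr),\qquad
   s:=\max_{j<m}\beta(x_j)-\beta(x_m). \]
Then
\[ |(f^m)'(x_0)|\geq\frac t{16}\min\bigl(1,e^{\Lambda/2-s}\bigr). \]
If $s\leq\Lambda/4$, then also $\rho(x_0,\dots,x_m)\geq t/2$.
\end{prop}
\begin{proof}
We use induction on $m$. The second statement follows from the first, for
lengths up to $m$, and Lemma~\ref{lem:branches}(a). Indeed, for the orbits
considered there, $t$ decreases at most by half and $s$ is at most
$\Lambda/4+16+\Lambda/20<\Lambda/2$.

To prove the first statement, suppose first that
$\beta(x_j)\leq\beta(x_m)+\Lambda/4$ for $0<j<m$. By induction,
Lemma~\ref{lem:branches}(b) applies. Its first alternative is what we want. In
the second, $\beta_{m-1}>\beta(x_m)-t/4>b$, so $u_{m-1}\geq\Lambda$ and
\[ |(f^m)'(x_0)|\geq\tfrac17e^{-\beta(x_0)}e^{u_{m-1}+\beta_{m-1}}
   \geq\tfrac17e^{\Lambda-t/4-s}\geq\tfrac t{16}e^{\Lambda/2-s}. \]

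Otherwise, let $x_i$ be a deepest point with $0<i<m$. Then $s=s_1+s_2$, where
$s_1:=(\beta(x_0)-\beta(x_i))^+$ and $s_2:=\beta(x_i)-\beta(x_m)>\Lambda/4$. By
induction,
\[ |(f^m)'(x_0)|\geq\frac\Lambda{160}\min\bigl(1,e^{\Lambda/2-s_1}\bigr)\cdot
   \frac t{16}\min\bigl(1,e^{\Lambda/2-s_2}\bigr), \]
which implies the claim.
\end{proof}

The same argument applies to orbits that end anywhere, as long as they end away
from the points of the singular orbit where the derivative is still small.

\begin{prop}[General orbits]\label{prop:general}
Suppose that $\Cond(n,b,\Lambda_0)$ holds. Let $A\geq b+\Lambda_0$ and $R>0$, and
set $Z:=\{z_j:j<n,\ |D_j|<Re^A\}$. Let $x_0,\dots,x_m$ be an orbit with
$1\leq m\leq n$, and set $t:=\min(\dist(x_m,Z),R)$ and
$M:=\max_{j<m}\beta(x_j)$. Then
\[ |(f^m)'(x_0)|\geq\frac t{16}\min\bigl(1,e^{A-M}\bigr). \]
If $M\leq A-16$, then also $\rho(x_0,\dots,x_m)\geq t/2$.
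\end{prop}
\begin{proof}
We may assume $t>0$. Again we use induction, and the second statement follows
from the first. If $\beta(x_j)\leq A-16$ for $0<j<m$, then
Lemma~\ref{lem:branches}(b) applies. In its second alternative $z_{m-1}\notin Z$,
and hence $|(f^m)'(x_0)|\geq Re^{A-M}/7$.

Otherwise, define $x_i$ and $s_1$ as in the previous proof, so that
$M=\beta(x_i)+s_1$ and $A-\beta(x_i)<16$. Proposition~\ref{prop:deep} gives
$|(f^i)'(x_0)|\geq\min(1,e^{16-s_1})$, and by induction
$|(f^{m-i})'(x_i)|\geq\frac t{16}\min(1,e^{A-\beta(x_i)})$. The product of these
bounds is at least the desired one.
\end{proof}

Choosing $R$ so small that $Z$ is empty, we obtain the following.

\begin{cor}\label{cor:crude}
Suppose that $\Cond(n,b,\Lambda_0)$ holds and that $|D_j|\geq d>0$ for $j<n$.
Then there is $c=c(b,d)>0$ such that $|(f^m)'(x_0)|$ and $\rho(x_0,\dots,x_m)$
are at least $ce^{-M}$ whenever $1\leq m\leq n$, $M\geq0$ and $\beta(x_j)\leq M$
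for $j<m$. \qed
\end{cor}

\begin{prop}[Orbits of bounded depth]\label{prop:shallow}
Let $\kappa_0$ be summable. Then the Julia set of $E_{\kappa_0}$ is $\C$.
Furthermore, for every $b\geq0$ there is $C_b\geq1$ such that
\[ \sum_{j=0}^m\frac1{|(E_\kappa^j)'(x_0)|}\leq C_b \]
for all $\kappa$ sufficiently close to $\kappa_0$ and all orbits $x_0,\dots,x_m$
of $E_\kappa$ with $\beta(x_j)\leq b$ for $j<m$.
\end{prop}
\begin{proof}
Let $f=E_{\kappa_0}$. An attracting or parabolic cycle would force $D_j\to0$.
Suppose that $f$ has a cycle of Siegel disks. If the depth is unbounded on it,
choose a cycle of invariant circles whose maximal depth $M$ is large. An orbit on
these circles returns infinitely often to depth at least $M-1$. By
Proposition~\ref{prop:deep}, its derivative at least doubles between such
returns, which is absurd. If the depth is bounded on the cycle, then by
Corollary~\ref{cor:crude} the inverse branches along the cycle are defined on
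disks of a fixed radius. Choose such a disk that meets the Julia set. A sequence
of the branches converges to the identity near its center, and hence on the whole
disk, which is also absurd. So the Fatou set is empty.

Next, suppose that $f$ has arbitrarily long orbits of depth at most $b+1$ with
$|(f^m)'(x_0)|\leq4$. By Corollary~\ref{cor:crude}, applied to $x_1,\dots,x_m$,
the real part of $x_0$ is bounded above. Translating $x_0$ by multiples of
$2\pi i$ and passing to a subsequence, we may assume that $x_0$ converges. By the
same corollary and Koebe's theorems, the derivatives of the maps $f^m$ are
bounded on a fixed disk about the limit. This is impossible, as the disk contains
a repelling periodic point.

So there is $p$ such that the derivative exceeds $4$ along all orbits of $f$ of
length $p$ and depth at most $b+1$. Let $\kappa$ be close to $\kappa_0$, and
consider an orbit of $E_\kappa$ of length $p$ and depth at most $b$. If
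$\re x_j\geq pb+1$ for some $j<p$, then its derivative is at least $2$. Otherwise
the orbit lies in a fixed compact set after translating $x_0$, and the same holds
by continuity. The claim follows by summing a geometric series.
\end{proof}

Finally, we show that the deep terms of the series $\sum1/|D_j|$ are dominated by
those at the records.

\begin{lem}[Records dominate]\label{lem:tree}
Suppose that
$\sum\{e^{-u_j}:j<n,\ \beta_j>b-\Lambda_0\}\leq e^{-\Lambda_0}$, and call a time
$j\leq n$ \emph{deep} if $\beta_j>b$. If $k$ is a deep record, then the sum of
$e^{-u_j}$ over all deep $j\geq k$ that precede the next record is at most
$2e^{-u_k}$. Moreover, $|D_k|$ at least doubles from one deep record to the next.
\end{lem}
\begin{proof}
Condition $\Cond(n,b-\Lambda_0,\Lambda_0)$ holds, so Proposition~\ref{prop:deep}
applies with $t=200$. In particular, $|D_j|\geq12|D_i|$ whenever $i<j$, the time
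$j$ is deep, and no time in $[i,j)$ is deeper than $j$. This proves the last
statement.

If $j$ is deep and not a record, let its \emph{parent} be the last $i<j$ with
$\beta_i\geq\beta_j$. The times in the sum are $k$ and its descendants. So it
suffices to show that $\sum_je^{u_i-u_j}\leq1/2$, summed over the children $j$ of
any $i$.

By Proposition~\ref{prop:deep}, we may apply Lemma~\ref{lem:branches}(b) to
$z_i,\dots,z_j$ with $t=200$. In the first alternative, $|D_j|\geq12|D_i|$. Since
$e^{u_i-u_j}\leq|D_i|/|D_j|$, and since $|D_j|$ grows by a factor of at least
$12$ from one child to the next, these children contribute at most $1/11$. In the
second alternative, $\beta_{j-i-1}>b-50$ and
$e^{u_i-u_j}\leq7e^{50}e^{-u_{j-i-1}}$. These children contribute at most
$7e^{50-\Lambda_0}$.
\end{proof}

\section{Transfer to the Parameter Plane}\label{sec:transfer}

Throughout this section, $\kappa_0$ is a summable parameter, and all constants
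may depend on it. We set $S:=\sum_{j\geq0}1/|D_j(\kappa_0)|$.

\begin{prop}[Transversality]\label{prop:transversality}
The sum $T:=\sum_{j\geq0}1/D_j(\kappa_0)$ is nonzero.
\end{prop}
\begin{proof}
Write $\kappa=\kappa_0$ and suppose that $T=0$. Since
$(z_j-\kappa)/D_j=1/D_{j-1}$ for $j\geq1$, we also have $\sum z_j/D_j=0$. Hence,
almost everywhere,
\[ q(z):=\sum_{j\geq0}\frac1{D_j(z-z_j)}
   =\sum_{j\geq0}\frac1{D_j}
    \Bigl(\frac1{z-z_j}+\frac{z_j-1}z-\frac{z_j}{z-1}\Bigr). \]
The $j$-th bracket has $L^1$-norm $O\bigl((1+|z_j|)\log(2+|z_j|)\bigr)$. As
$\log(2+|z_j|)=O(1+|z_{j-1}|)$, the norm of the $j$-th term is
$O(|D_j|^{-1}+|D_{j-1}|^{-1}+|D_{j-2}|^{-1})$. Thus $q\in L^1(\C)$.

Put $w=f(z)$. By the partial fraction expansion of the cotangent,
\[ \sum_{m\in\mathbb Z}q(z+2\pi im)
   =\sum_{j\geq0}\frac{e^{z_j}}{D_j(w-z_{j+1})}
   =\sum_{j\geq0}\frac{(z_j-\kappa)^2}{D_j(w-z_j)}=q(w)f'(z)^2; \]
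for the last step, use
$(w-\kappa)^2=(z_j-\kappa)^2+(w-z_j)(w+z_j-2\kappa)$. Integrating absolute values
over a strip of height $2\pi$, we see that equality holds almost everywhere in
the triangle inequality for the sum on the left. Define $\mu:=q/|q|$ where
$q\neq0$. Then, up to null sets, the set $\{q\neq0\}$ is forward invariant,
$\mu=(\mu\circ f)\cdot(f'/|f'|)^2$ on it, and $\mu(z+2\pi i)=\mu(z)$ wherever
both sides are defined.

Since $z_j\neq\kappa$ for $j\geq1$, dominated convergence gives
$\int_{\D(\kappa,r)}|q-1/(z-\kappa)|=o(r)$ as $r\to0$. So, on small disks about
$\kappa$, the function $\mu$ is close in measure to $|z-\kappa|/(z-\kappa)$. Let
$\psi_k$ be the branch of $f^{-k}$ taking $z_k$ to $\kappa$; recall that
$\psi_k'(z_k)\to0$.

If the singular orbit is unbounded, then $\rho_k\to\infty$ along a subsequence.
This follows from Proposition~\ref{prop:deep} if the depths are unbounded, and
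from Proposition~\ref{prop:general} otherwise. Then $\psi_k$ is asymptotically
affine on $\D(z_k,10)$. So $\mu(z_k+w)$ is close in measure to a constant
multiple of $|w|/w$ on $\D(0,10)$, which contradicts periodicity.

If the singular orbit is bounded, then $\rho_k$ is bounded below by
Corollary~\ref{cor:crude}. Along a subsequence, $z_k\to\zeta\neq\kappa$, and the
maps $|D_k|(\psi_k-\kappa)$ converge near $\zeta$ to a univalent map $\psi$ with
$\psi(\zeta)=0$. Thus $q\neq0$ almost everywhere near $\zeta$, and $\mu$ has the
same argument as $(\psi')^2/\psi$ there. By Proposition~\ref{prop:classical},
$q\neq0$ almost everywhere in $\C$, and $\zeta$ has an iterated preimage
$\zeta'\neq\zeta$ close to $\zeta$. Near $\zeta'$, the function $\mu$ agrees
almost everywhere both with a continuous function and with the pullback of its
singularity at $\zeta$. This is impossible.
\end{proof}

We measure how closely a parameter resembles $\kappa_0$ up to time $k$ by
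\[ d_k(\kappa):=|\kappa-\kappa_0|
   +\sum_{j\leq k}\Bigl|\frac1{D_j(\kappa)}-\frac1{D_j(\kappa_0)}\Bigr|. \]
Near such a parameter, $z_k$ is a good coordinate on any scale on which the
dynamical inverse branches exist.

\begin{prop}[Parameter charts]\label{prop:charts}
There is $C_1\geq1$, and for every $K\geq1$ there is $\eps>0$, with the following
property. Let $k\geq1/\eps$ and $d_k(\kappa_1)\leq\eps$. Let $\rho>0$, let $V$ be
an open convex set with $z_k(\kappa_1)\in V$ and $\diam V\leq K\rho$, and set
\[ W:=\bigl\{\kappa:z_k(\kappa)\in V\text{ and }
   |\log D_j(\kappa)-\log D_j(\kappa_1)|\leq C_1K\text{ for all }j\leq k\bigr\}. \]
If $\rho_k\geq\rho$ throughout $W$, then the function $z_k$ has an inverse branch
$g:V\to W$ with $g(z_k(\kappa_1))=\kappa_1$. Moreover,
$|g'|\asymp1/|D_k(\kappa_1)|$, with constants depending on $K$, and
$\sum_{j\leq k}1/|D_j|\leq S+1$ on $g(V)$.
\end{prop}
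\begin{remark}
On $W$, each $z_j$ with $j<k$ differs by at most $2C_1K$ from its value at
$\kappa_1$.
\end{remark}
\begin{proof}
Call $\kappa$ \emph{tame} if $\sum_{j\leq k}1/|D_j|<S+1$ and $|T_k|>|T|/2$. For
small $\eps$, the parameter $\kappa_1$ is tame. Let $\kappa\in W$ be tame. For
$l\leq k$, the map $f^l$ is univalent on $\D(\kappa,\rho/(4|D_k|))$. Therefore
\[ N_l:=\sum_{i<l}D_i=\frac{(f^l)''(\kappa)}{(f^l)'(\kappa)} \]
satisfies $|N_l|\leq16|D_k|/\rho$. By \eqref{eq:derivative}, for $j\leq k$,
\[ |(\log D_j)'|=\Bigl|\sum_{i<j}D_iT_i\Bigr|
   =\Bigl|\sum_{l<j}\frac{N_j-N_l}{D_l}\Bigr|
   \leq\frac{32(S+1)|D_k|}\rho\leq\frac{C_1}\rho|z_k'|, \]
where $C_1:=64(S+1)/|T|$.

Now continue the local inverse of $z_k$ along a segment in $V$ starting at
$z_k(\kappa_1)$. As long as the parameter $\kappa$ is tame, the estimate above
keeps it in $W$, and \eqref{eq:derivative} gives $|g'|\asymp1/|D_k(\kappa_1)|$.
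By \eqref{eq:rhobound}, it follows that
$|\kappa-\kappa_1|=O(1/|D_{k-1}(\kappa_1)|)$, which tends to $0$ with $\eps$. For
any $n$, we also have
\[ \sum_{n<j\leq k}\frac1{|D_j(\kappa)|}
   \leq e^{C_1K}\Bigl(\eps+\sum_{j>n}\frac1{|D_j(\kappa_0)|}\Bigr). \]
Choosing first $n$ large and then $\eps$ small, we make $d_k(\kappa)$ as small as
we like. So $\kappa$ stays tame, with room to spare, and the continuation never
stops.
\end{proof}

\begin{cor}[Charts at records]\label{cor:records}
For every $K\geq1$, there are $\eps,c\in(0,1)$ and $C_0,\Lambda_1\geq1$ with the
following property. Let $k\geq1/\eps$ be a record for a parameter $\kappa_1$ with
$d_k(\kappa_1)\leq\eps$, and suppose that $\kappa_1$ satisfies
$\Cond(k,\beta_k-\Lambda,\Lambda)$ for some $\Lambda\geq\Lambda_1$. Let $V$ be
the $\Lambda/100$-neighborhood of the segment from $z_k$ to $z_k-K\Lambda$, and
let $s:=\Lambda/|D_k|$; here all quantities are evaluated at $\kappa_1$.

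Then $s\leq40/|D_{k-1}|$, and $z_k$ has an inverse branch $g$ on $V$ with
$|g'|\asymp1/|D_k|$, such that the following hold.
\begin{enumerate}
\item[(a)] On $g(V)$, each $\log D_j$ with $j\leq k$ differs by at most $C_0$
from its value at $\kappa_1$. Every parameter in $g(V)$ with $u_k<-3$ is
hyperbolic.
\item[(b)] $\D(\kappa_1,cs)\subset g(\D(z_k,\Lambda/100))$ and
$g(V)\subset\D(\kappa_1,s/c)$.
\item[(c)] If $u_k(\kappa_1)\leq(K-1)\Lambda$, then $g(V)$ contains a disk of
radius $cs$ on which $u_k<-3$.
\end{enumerate}
\end{cor}
\begin{proof}
We apply Proposition~\ref{prop:charts} with $\rho=\Lambda/40$ and with $40(K+1)$
in place of $K$; set $C_0:=40(K+1)C_1$. If $\Lambda_1$ is large, then every
$\kappa\in W$ satisfies $\Cond(k,\beta_k(\kappa_1)-\Lambda/2,\Lambda/2)$, and
$\beta_j(\kappa)\leq\beta_k(\kappa)+2C_0+\Lambda/100$ for $j<k$. So
Proposition~\ref{prop:deep} gives $\rho_k(\kappa)\geq\Lambda/40$, as required.
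The remaining statements follow from \eqref{eq:rhobound},
Lemma~\ref{lem:attracting}(a) and Koebe's theorem. For (c), note that
$u_k=\log|D_k|+\re z_k$, and use the disk $\D(z_k-K\Lambda,\Lambda/100)$.
\end{proof}

\section{Area of the Set of Summable Parameters}

\begin{thm}\label{thm:area}
The set of summable parameters has zero area.
\end{thm}
\begin{proof}
Summable parameters belong to $\NH$, and almost every point of $\NH$ is a density
point of $\NH$. So let $\kappa_0$ be a summable density point of $\NH$. Unless
stated otherwise, all quantities refer to $\kappa_0$.

The idea is as follows. If the singular orbit went far to the left or to the
right too early, then a definite proportion of nearby parameters would be
hyperbolic. So the orbit grows slowly. This in turn gives small hyperbolic disks
on so many scales that only a null set can avoid them.

\begin{claim}{Claim 1}
For every $K_0\geq1$, we have $\beta_j\leq u_j/K_0$ for all large $j$.
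\end{claim}
\begin{subproof}
Suppose not. Since $u_j\to\infty$, the exceptional depths are unbounded. So for
every large $b$ there is a first time $k$ with $\beta_k>b$ and
$u_k\leq2K_0(\beta_k-b)$. Set $\Lambda:=(\beta_k-b)/2$, so that
$u_k\leq4K_0\Lambda$. As $b\to\infty$, we have $k\to\infty$ and hence
$\Lambda\to\infty$. By minimality of $k$, condition
$\Cond(k,\beta_k-\Lambda,\Lambda)$ holds.

The time $k$ is a record. Otherwise, let $i<k$ be a deepest earlier time.
Proposition~\ref{prop:deep} gives $|D_k|>e^{\beta_k-\beta_i}|D_i|$, and thus
$u_k>u_i>2K_0(\beta_k-b)$, a contradiction.

By Corollary~\ref{cor:records} with $K=4K_0+1$, a definite proportion of
$\D(\kappa_0,s/c)$ is hyperbolic, and $s\to0$ as $b\to\infty$. So $\kappa_0$ is
not a density point of $\NH$.
\end{subproof}

Define $X(L):=\max\{\re z_j:\log|D_j|\leq L\}$, and set $C_2:=2C_1+100$ and
$C_3:=3C_1+21$. We shall use the following observation twice. Let $i<n$, let $M$
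be large, and suppose that
\begin{equation}\label{eq:exit}
 \beta_j\leq M\ \text{ for }i\leq j<n\qquad\text{and}\qquad
 \re z_n\geq X(M+C_3)+C_2.
\end{equation}
Let $W$ be as in Proposition~\ref{prop:charts}, for $\kappa_1=\kappa_0$, $k=n$,
$K=1$ and $V=\D(z_n,10)$. Then
\begin{equation}\label{eq:exitradius}
 \rho\bigl(z_i(\kappa),\dots,z_n(\kappa)\bigr)\geq40
 \qquad\text{for all }\kappa\in W.
\end{equation}
Indeed, all $\kappa\in W$ satisfy $\Cond(n,b,\Lambda_0)$ with a fixed $b$. We
apply Proposition~\ref{prop:general} with $R=80$ and $A=M+2C_1+16$. The points of
$Z$ have real parts at most $X(M+C_3)+2C_1$, so $t=80$.

\begin{claim}{Claim 2}
$X(L)\leq\frac1{20}\log L$ for all large $L$.
\end{claim}
\begin{subproof}
Fix a large $K_0$, let $k$ be large and put $L:=\log|D_k|$. Let
$M:=\max_{j<k}\beta_j^+$. By Corollary~\ref{cor:crude},
$\log|D_j|\leq L+M+O(1)$ for $j<k$. With Claim~1, this gives $M\leq2L/K_0$.
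Suppose that
\begin{equation}\label{eq:tooright}
 x:=\re z_k\geq\max\bigl(X(3L/K_0)+C_2,\ 2\log\log L\bigr).
\end{equation}
By \eqref{eq:exitradius} with $i=0$ and Proposition~\ref{prop:charts}, the
function $z_k$ has an inverse branch $g$ on $\D(z_k,10)$. On its image,
$k\leq(S+1)\max_{j\leq k}|D_j|$, and hence $\log\Sigma_k=O(L)$.

Choose a disk in $\D(z_k,10)$ of radius $1/2$ whose center lies in
$x+2\pi i\mathbb Z$. On this disk, $\zeta(w):=z_{k+1}(g(w))=e^w+g(w)$ is
univalent with bounded distortion, has derivative of order $e^x$, and satisfies
$\re\zeta\geq e^x/3\geq(\log L)^2/3$. So $\cos(\im\zeta)\leq-1/2$ on a definite
proportion of the disk. For the corresponding parameters,
\[ \beta_{k+2}\geq\tfrac12e^{\re\zeta}-O(1),\qquad\text{while}\qquad
   \log\Sigma_{k+2}=O(L+\re\zeta). \]
These parameters are hyperbolic by Lemma~\ref{lem:attracting}(b). They fill a
definite proportion of a disk about $\kappa_0$ of radius $O(1/|D_k|)$.

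Thus \eqref{eq:tooright} holds for only finitely many $k$, and so
$X(L)\leq\max(X(3L/K_0)+C_2,\,2\log\log L)$ for all large $L$.Iterating this inequality,
\[ X(L)\leq\frac{C_2\log L}{\log(K_0/3)}+2\log\log L+O(1). \]
Since $C_2$ does not depend on $K_0$, the claim follows.
\end{subproof}

Fix a large constant $b_0$ and put $x_*:=\log b_0-1$.

\begin{claim}{Claim 3}
There is $c_0>0$ with the following property. For every large $a$, there is $n$
with $a+\frac12a^{1/10}\leq\log|D_n|\leq a+a^{1/5}$ such that
Proposition~\ref{prop:charts} applies at time $n$, with $K=1$, to one of the
following disks:
\begin{enumerate}
\item[(I)] $V=\D(z_n,10)$, where $x_*\leq\re z_n\leq\frac1{20}\log(2a)$;
\item[(II)] $V=\D(z_n,c_0)$, where $-b_0\leq\re z_n\leq x_*$.
\end{enumerate}
\end{claim}
\begin{subproof}
Put $h:=a^{1/10}$. For $0\leq l\leq\log_2a+2$, let $i_l$ be the first time $j$
with $\log|D_j|\geq a+lh$. By Claim~2, we have $|z_j-\kappa_0|\leq(2a)^{1/20}$ up
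to the last of these times. In particular, all depths in this range are at most
$2a^{1/20}$, and $\log|D_j|$ grows by less than $\log a$ per step.

Let $M_l$ be the maximum of $b_0$ and of the depths at the times in
$[i_l,i_{l+1})$. As $b_0\leq M_l\leq a$, there is $l\leq\log_2a$ with
$M_l\leq2M_{l+1}$. Put $i:=i_l$. If $M_{l+1}=b_0$, let $n:=i_{l+1}$. Otherwise,
choose $n+1\in[i_{l+1},i_{l+2})$ with $\beta_{n+1}=M_{l+1}$; then
$\re z_n\geq\log M_{l+1}-1$. In both cases, the depths in $[i,n)$ are at most
$2M_{l+1}$. Corollary~\ref{cor:crude} gives
$\log|D_n|\geq a+(l+1)h-O(a^{1/20})$. Hence $|D_n|\geq e^{h/2}|D_i|$, and
$\log|D_n|$ lies in the stated range.

If $\re z_n\geq\log M_{l+1}-1$, we take the disk (I) and $\rho:=20$. By Claim~2,
condition \eqref{eq:exit} holds with $M=2M_{l+1}$, provided that $b_0$ is large.
Otherwise $M_{l+1}=b_0$, and we take the disk (II) and $\rho:=2c_0$, with $c_0$
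small. By \eqref{eq:exitradius} or Corollary~\ref{cor:crude}, respectively, the
branch from time $n$ to time $i$ is defined on $\D(z_n(\kappa),2\rho)$ for all
$\kappa\in W$. It maps $\D(z_n(\kappa),\rho)$ to a set of diameter $O(e^{-h/2})$.
On the other hand, $\rho_i(\kappa)\geq\exp(-3a^{1/20})$ by
Corollary~\ref{cor:crude}. So $\rho_n(\kappa)\geq\rho$, as required.
\end{subproof}

\begin{claim}{Claim 4}
For every large $a$, there is $s\in[\exp(-a-a^{1/5}),e^{-a}]$ such that
$\D(\kappa_0,s)$ contains a disk of hyperbolic parameters of radius $a^{-1/9}s$.
\end{claim}
\begin{subproof}
Let $n$, $V$ and the inverse branch $g$ be given by Claim~3. Put
$y_1:=2\log a+\pi i$, so that $f(y_1)=\kappa_0-a^2$. We first find a point $w$ in
the concentric disk of half the radius of $V$, and $p\geq1$, such that
\begin{equation}\label{eq:route}
 f^p(w)\in y_1+2\pi i\mathbb Z\qquad\text{and}\qquad
 \sum_{0\leq i\leq j\leq p}|(f^{j-i})'(f^i(w))|\leq a^{1/15}.
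\end{equation}

In case (I), let $x:=\re z_n$. Define $y_{l+1}:=\log(y_l-\kappa_0)$, using the
principal branch, and let $p$ be minimal with $\re y_p\leq e^x$. Then
$\re y_p>0$. The image of $\D(z_n,5)$ contains the annulus
$\{e^{x-3}<|y-\kappa_0|<e^{x+3}\}$, and hence a point of $y_p+2\pi i\mathbb Z$.
Let $w\in\D(z_n,5)$ be a preimage of this point. All derivatives of $f$ along the
orbit of $w$ are large, and their product is at most
$e^{x+5}\prod_{l<p}|y_l-\kappa_0|\leq a^{1/20}(\log a)^2$. This gives
\eqref{eq:route}.

In case (II), Propositions~\ref{prop:classical} and~\ref{prop:shallow} and
compactness modulo $2\pi i$ show that a fixed iterate of $f$ maps
$\D(z_n,c_0/2)$ over $\D(x_*,5)$. The derivatives along these steps are bounded,
and we continue as in case (I).

Now let $|w'-w|<a^{-1/10}$ and $\kappa:=g(w')$. Then $z_n(\kappa)=w'$ and
$|\kappa-\kappa_0|\leq e^{-a}$. By \eqref{eq:route} and induction, the points
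$z_{n+j}(\kappa)$ and $f^j(w)$ differ by $O(a^{-1/10}|(f^j)'(w)|+e^{-a/2})$ for
$j\leq p$. So $\beta_{n+p+1}(\kappa)\geq a^2/2$. As in Claim~2,
$\log\Sigma_{n+p+1}(\kappa)=O(a)$, and $\kappa$ is hyperbolic by
Lemma~\ref{lem:attracting}(b). The claim follows from Koebe's theorem, with $s$ a
constant multiple of $1/|D_n|$.
\end{subproof}

To complete the proof, let $E\subset\NH$ be a bounded set of parameters that
satisfy the conclusion of Claim~4 for all $a\geq a_0$, with a common $a_0$. It
suffices to show that $E$ has zero outer area. The sets
\[ A_l:=\bigl\{\kappa:\dist(\kappa,E)\leq1\text{ and }
   e^{-(l+1)^2}<\dist(\kappa,\NH)\leq e^{-l^2}\bigr\} \]
are disjoint and have finite total area. Apply Claim~4 with $a=l^2$, for large
$l$. The hyperbolic disk, shrunk to half its radius, lies in $A_l$ and fills a
proportion $l^{-4/9}/4$ of $\D(\kappa_0,s)$. By Vitali's lemma,
$\area(A_l)\geq l^{-4/9}\area(E)/100$. Since $\sum l^{-4/9}$ diverges,
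$\area(E)=0$.
\end{proof}

\section{Density of Hyperbolic Parameters}

It remains to treat those parameters near a summable one that are not summable
themselves.

\begin{thm}\label{thm:density}
Every summable parameter $\kappa_0$ is a Lebesgue density point of $\Hyp$.
\end{thm}
\begin{remark}
With $\lambda=e^\kappa$, we have $z_n-\kappa=\lambda\lambda_n$ and
$D_n=\lambda^n\lambda_1\cdots\lambda_n$. Since an attracting cycle attracts the
singular value, this completes the proof of Theorem~\ref{thm:main}.
\end{remark}
\begin{proof}
Let us first outline the strategy. We give each time a score, in such a way that
a parameter whose scores stay above a given level is summable. Whenever the score
drops below a level for the first time, Corollary~\ref{cor:records} applies. A
sudden drop through many levels almost always produces an attracting cycle. A
gradual descent gives many separate opportunities for an attracting cycle, each
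of definite probability.

Fix the constants of Corollary~\ref{cor:records} for $K=5$. We may assume that
$\Lambda_1\geq\Lambda_0$ and $\eps\leq e^{-\Lambda_1}$. Choose $b\geq0$ such that
\[ \sum\bigl\{e^{-u_j(\kappa_0)}:\beta_j(\kappa_0)>b-\Lambda_1-1\bigr\}
   \leq e^{-\Lambda_1}/3. \]
If the depths $\beta_j(\kappa_0)$ are bounded, we choose $b$ so that this sum is
empty. Let $C_b$ be as in Proposition~\ref{prop:shallow}. From now on, implied
constants depend only on these choices.

Let $m\geq3$ be an integer and $\eta:=1/m^2$. We then choose, in this order, a
large number $\Theta$, a large time $N$ and a small radius $r=e^{-a}$. In
particular, we require that $u_j(\kappa_0)\geq10\,\Theta$ for $j\geq N$. If the
depths $\beta_j(\kappa_0)$ are unbounded, we also require that $N$ is a record
with $\beta_N>b$; this then holds throughout $\D(\kappa_0,r)$. For $j\geq N$,
define the \emph{score}
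\[ \sigma_j:=u_j/\theta_j,\qquad\text{where}\quad
   \theta_j:=\Theta+(\beta_j-a)^+. \]
We say that $\kappa$ \emph{fails at level $\nu$ at time $j$} if $j\geq N$ is the
first time with $\sigma_j<\nu$.

\begin{claim}{Claim 1}
Let $\kappa\in\D(\kappa_0,r)$ and $k\geq N$, and suppose that
$\sigma_j\geq\eta^m$ for $N\leq j<k$. Then
\begin{equation}\label{eq:tail}
 \sum_{N\leq j<k}e^{-u_j}\leq\eps/3.
\end{equation}
\end{claim}
\begin{subproof}
We begin with some consequences of \eqref{eq:tail}. By continuity at the times
before $N$, it implies that $d_k(\kappa)\leq\eps$ and
\begin{equation}\label{eq:deepsum}
 \sum\{e^{-u_j}:j<k,\ \beta_j>b-\Lambda_1\}\leq e^{-\Lambda_1}.
\end{equation}
Call $l$ a \emph{leader} if $l=N$, or if $l>N$ is a record with $\beta_l>b$. Each
$j\geq N$ is \emph{led} by the last leader $l\leq j$. By Lemma~\ref{lem:tree} for
the deep times, and Proposition~\ref{prop:shallow} for the stretches between
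them,
\begin{equation}\label{eq:leader}
 \sum\{e^{-u_j}:j\leq k\text{ is led by }l\}\leq2C_b\,e^{-u_l}.
\end{equation}

Call a leader $l\leq k$ \emph{old} if $l=N$ or $|D_l|\leq c\Lambda_1/r$, and
\emph{new} otherwise. By \eqref{eq:deepsum}, Corollary~\ref{cor:records} applies
at every leader $l>N$, with $\Lambda=\Lambda_1$. If $l$ is old, then
$\kappa_0\in g(V)$. Together with continuity for $l=N$, this shows that
\begin{equation}\label{eq:old}
 u_l(\kappa)=u_l(\kappa_0)+O(1)\qquad\text{for old leaders }l.
\end{equation}

We now prove the claim by induction on $k$. Suppose that \eqref{eq:tail} holds
and that $\sigma_j\geq\eta^m$ for $N\leq j\leq k$. If $l$ is the $p$-th new
leader, then $\log|D_l|\geq a+p\log2-O(1)$ by Lemma~\ref{lem:tree}. Therefore
\[ u_l\geq\eta^m(\Theta+\log|D_l|-u_l-a)
   \geq\eta^m\bigl(\Theta+p\log2-O(1)\bigr)-u_l. \]
So the sum of $e^{-u_l}$ over the new leaders is arbitrarily small if $\Theta$ is
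large. By \eqref{eq:old}, the sum over the old leaders is arbitrarily small if
$N$ is large. By \eqref{eq:leader}, we obtain \eqref{eq:tail} for $k+1$.
\end{subproof}

\begin{claim}{Claim 2}
Let $\eta^m\leq\nu\leq\eta$, and suppose that
$\kappa\in\NH\cap\D(\kappa_0,r)$ fails at level $\nu$ at time $j$. Let $k$ be the
leader of $j$. Then $\sigma_k<2\nu$, and $k=j$ if $\sigma_j<\nu/2$.
Corollary~\ref{cor:records}, including (c), applies at $\kappa$ and $k$ with
$\Lambda:=\nu\theta_k/2$, and $cs\leq r$. On $g(V)$, the scores
$\sigma_N,\dots,\sigma_{k-1}$ differ from their values at $\kappa$ by factors of
at most $2$.
\end{claim}
\begin{subproof}
By Claim~1, the consequences of \eqref{eq:tail} hold up to time $j$. From
\eqref{eq:leader}, we get $u_k\leq u_j+O(1)$. Since
$\Theta\leq\theta_j\leq\theta_k$, this gives $\sigma_k<2\nu$. If
$\sigma_j<\nu/2$, it gives $\sigma_k<\nu$, and hence $k=j$.

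By \eqref{eq:old}, an old leader $l$ has $u_l\geq9\Theta$ and $\beta_l<a$, so its
score is at least $9$. Thus $k$ is new, and
\[ \beta_k=\log|D_k|-u_k\geq a-2\theta_k-O(1). \]
Whether or not $\beta_k\leq a$, it follows that $\beta_k-\Lambda\geq a-4\Theta$.
For small $r$, this exceeds all depths at times before $N$. If $N\leq i<k$ and
$\beta_i>\beta_k-\Lambda$, then
$u_i\geq\nu\theta_i\geq\nu(\theta_k-\Lambda)\geq\Lambda$. So
$\Cond(k,\beta_k-\Lambda,\Lambda)$ holds. Also $u_k<4\Lambda$, and
$\Lambda\geq\eta^m\Theta/2$ is large. Hence the corollary applies, and the
statement about the scores follows from its part (a).

Finally, suppose that $cs>r$. Then $\kappa_0\in g(\D(z_k,\Lambda/100))$, so
$u_k(\kappa_0)\leq3\theta_k$. Also $|D_k|\leq\theta_k/r$, and $u_k\geq-3$ because
$\kappa\in\NH$. Hence $\beta_k\leq a+\log\theta_k+3$, which forces
$\theta_k\leq2\Theta$. So $u_k(\kappa_0)\leq6\Theta$, contradicting the choice
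of $N$.
\end{subproof}

For $1\leq i<m$, let $F_i$ be the set of $\kappa\in\NH\cap\D(\kappa_0,r)$ that
fail at the levels $\eta^i$ and $\eta^{i+1}$ at the same time.

\begin{claim}{Claim 3}
$\area(F_i)=O(\eta r^2)$.
\end{claim}
\begin{subproof}
Let $\kappa\in F_i$, and apply Claim~2 with $\nu=\eta^i$. Then $k$ is the time of
failure and $u_k<2\eta\Lambda$. Consider the disk $\Delta:=\D(\kappa,cs)$.
Throughout $\Delta$, the scores before time $k$ are at least
$\eta^i/2>\eta^{i+1}$. Furthermore, $u_k\leq\Lambda/2$ on $\Delta$, and
$\theta_k$ changes by a factor of at most $2$, so $\sigma_k<\eta^i$ there.

Therefore every parameter in $F_i\cap\Delta$ fails at both levels at time $k$,
and satisfies $-3\leq u_k<4\eta\Lambda$. Its point $z_k$ then lies in a fixed
vertical strip of width $4\eta\Lambda+2C_0+3\leq5\eta\Lambda$. Since $g$ has
bounded distortion, $\area(F_i\cap\Delta)=O(\eta)\area(\Delta)$. All these disks
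lie in $\D(\kappa_0,2r)$, so the claim follows from Vitali's lemma.
\end{subproof}

Let $F$ be the set of $\kappa\in\NH\cap\D(\kappa_0,r)$ that fail at level
$\eta^m$ but belong to none of the sets $F_i$.

\begin{claim}{Claim 4}
$\area(F)=O(r^2/m)$.
\end{claim}
\begin{subproof}
For $3\leq i\leq m$, let $H_i$ consist of those parameters in
$\D(\kappa_0,2r/c^2)$ that have a negative score, and for which the minimum of
the scores preceding the first negative one lies in
$[\eta^i/2,\,2\eta^{i-2}]$. No parameter belongs to more than four of these sets.

Let $\kappa\in F$, and apply Claim~2 with $\nu=\eta^i$. The minimum of the scores
of $\kappa$ before time $k$ is at least $\eta^i$. It is less than $\eta^{i-2}$,
since otherwise $\sigma_k<2\eta^i\leq\eta^{i-1}$ would imply
$\kappa\in F_{i-2}$. So the disk provided by Corollary~\ref{cor:records}(c) is
contained in $H_i$. It fills a definite proportion of $\D(\kappa,s/c)$. By
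Vitali's lemma, $\area(F)=O(\area(H_i))$, and we obtain the claim by summing
over $i$.
\end{subproof}

A parameter in $\D(\kappa_0,r)$ that never fails at level $\eta^m$ is summable by
Claim~1. By Theorem~\ref{thm:area}, these parameters have zero area. Claims~3
and~4 thus show that, for all sufficiently small $r$,
\[ \area\bigl(\NH\cap\D(\kappa_0,r)\bigr)=O(m\eta r^2+r^2/m)=O(r^2/m). \]
Since $m$ was arbitrary, this completes the proof.
\end{proof}

\end{document}
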